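\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\loc{{\rm loc}}
\def\ff{{\mathsf f}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Schauder estimates for nonuniformly elliptic systems]{Schauder estimates for nonuniformly elliptic systems:\\ the limit case and exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vector-valued local minimizers of
\[
\int_\Omega F(x,Du)\,dx,\qquad \Omega\subset\R^n,\quad n\ge2,
\]
where $F$ depends on the modulus of the gradient and is only $\alpha$-H\"older continuous in $x$, are locally Lipschitz continuous in two nonuniformly elliptic regimes. The first is $(p,q)$-growth with
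\[
1\le\frac qp\le1+\frac\alpha n,
\]
equality included. The second contains energies growing faster than any power, such as $\exp(c(x)|Du|^{p(x)})$ and iterated exponentials. If $F$ has the usual behaviour for bounded gradients, then $Du$ is locally H\"older continuous.
\end{abstract}

\maketitle

\section{Introduction}

Schauder theory asks whether H\"older continuous coefficients produce solutions with H\"older continuous gradient. We consider this question for the minimizers $u:\Omega\to\R^N$, $N\ge1$, of
\begin{equation}\label{functional}
\int_\Omega F(x,Du)\,dx,
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, is bounded and open, and the ratio between the extreme eigenvalues of $F_{\xi\xi}(x,\xi)$ may be unbounded as $|\xi|\to\infty$. For such integrals the main difficulty is the local boundedness of $Du$. The two classical families are the energies with $(p,q)$-growth, introduced by Marcellini \cite{M89,M91}, and those with exponential growth \cite{Lie,M96}. As is customary for systems since Uhlenbeck \cite{U77}, the density will depend on $\xi$ through $|\xi|$.

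When $F$ is weakly differentiable in $x$, the Euler--Lagrange system can be differentiated. For $(p,q)$-growth and coefficients in $W^{1,r}$, $r>n$, Eleuteri, Marcellini and Mascolo \cite{EMM16} obtained Lipschitz bounds if $q/p<1+1/n-1/r$. Together with Passarelli di Napoli \cite{EMMP}, they recently reached the equality, for $N=1$, at the price of a logarithm in the integrability assumption; see also \cite{EP}. Fast growth is treated in \cite{BM,DM21,DiM,MM}, always for densities that are autonomous or weakly differentiable in $x$.

With $\alpha$-H\"older coefficients the corresponding condition is
\begin{equation}\label{gap}
\frac qp<1+\frac\alpha n .
\end{equation}
De Filippis and Mingione established the first nonuniformly elliptic Schauder estimates in \cite{DM23}, and covered the whole range \eqref{gap} in \cite{DM25}. These results are scalar and use the strict inequality. Equality is admissible for double phase integrals \cite{BCM}, whose pointwise ellipticity ratio is bounded; see also \cite{CM,HO}. For systems, De Filippis, De Filippis and H\"ast\"o \cite{DDH} have developed a theory for doubling densities at nearly linear growth, which includes
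\begin{equation}\label{logdp}
|\xi|\log(1+|\xi|)+a(x)|\xi|^q,\qquad 0\le a\in C^{0,\alpha},
\end{equation}
when $1<q<1+\alpha/n$. To our knowledge, Schauder theory has remained open for general radial $(p,q)$-systems at the sharp rate, and for exponential growth even when $N=1$. We settle both cases by one argument, which also reaches the equality in \eqref{gap}.

Our hypotheses are as follows. Fix $0<\nu\le1\le L$ and $\alpha\in(0,1]$. Throughout the paper
\begin{equation}\label{F0}
F(x,\xi)=\int_0^{|\xi|}f(x,t)\,dt,\qquad f(x,0)=0,\qquad \nu\le f(x,1)\le L,
\end{equation}
where $f$ is continuous on $\Omega\times[0,\infty)$, and $f(x,\cdot)$ is nondecreasing on $[0,\infty)$ and of class $C^1$ on $[1,\infty)$. By \emph{$(p,q)$-growth} we mean that, for some $1\le p\le q$ with $q>1$ and for all $x,y\in\Omega$,
\begin{equation}\label{PQ}
\begin{cases}
\nu t^{p-2}\le f_t(x,t)\le Lt^{q-2}&\text{for }t\ge1,\\
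|f(x,t)-f(y,t)|\le L|x-y|^\alpha(1+t)^{q-1}&\text{for }t\ge0.
\end{cases}
\end{equation}
To allow arbitrarily fast growth we assume instead that, for some $\sigma>0$,
\begin{equation}\label{FG}
\begin{cases}
\nu f(x,t)\le tf_t(x,t)\le Lf(x,t)^{1+\sigma}&\text{for }t\ge1,\\
|f(x,t)-f(y,t)|\le L|x-y|^\alpha\big(1+f(x,t)+f(y,t)\big)^{1+\sigma}&\text{for }t\ge0.
\end{cases}
\end{equation}
In both cases ellipticity is required only for large gradients.

\begin{definition}
We call $u\in W^{1,1}_\loc(\Omega;\R^N)$ a local minimizer of \eqref{functional} when $F(x,Du)\in L^1_\loc(\Omega)$ and
\[
\int_BF(x,Du)\,dx\le\int_BF(x,Dv)\,dx
\]
for every ball $B\Subset\Omega$ and every $v\in u+W^{1,1}_0(B;\R^N)$.
\end{definition}

The results below apply to every local minimizer, with no hypothesis on the Lavrentiev gap. We begin with the limit case.

\begin{theorem}\label{T1}
Let $u$ be a local minimizer of \eqref{functional} under \eqref{F0} and \eqref{PQ}, with
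\[
\frac qp=1+\frac\alpha n.
\]
Then $u\in W^{1,\infty}_\loc(\Omega;\R^N)$. More precisely, there are $\varepsilon_0,C>0$, depending only on $n,p,\alpha,\nu,L$, such that
\[
\|Du\|_{L^\infty(B_{R/2})}\le C\Big(1+\frac1{R^n}\int_{B_R}F(x,Du)\,dx\Big)^{\frac2{p(2-\alpha)}}
\]
for every ball $B_R\Subset\Omega$ with $R\le1$ and $\int_{B_R}F(x,Du)\,dx\le\varepsilon_0$.
\end{theorem}

The last condition holds on all sufficiently small balls around any given point. Below the limit it can be dropped.

\begin{theorem}\label{T2}
Let $u$ be a local minimizer of \eqref{functional} under \eqref{F0}, \eqref{PQ} and \eqref{gap}. Then, for every $B_R\Subset\Omega$ with $R\le1$,
\begin{align*}
\|Du\|_{L^\infty(B_{R/2})}\le{}&C\Big(1+\frac1{R^n}\int_{B_R}F(x,Du)\,dx\Big)^{\frac2{2p-n(q-p)}}\\
&+C\Big(\int_{B_R}F(x,Du)\,dx\Big)^{\frac\alpha{\alpha p-n(q-p)}},
\end{align*}
where $C=C(n,p,q,\alpha,\nu,L)$.
\end{theorem}

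The number $1+\alpha/n$ cannot be increased. Indeed, for $1<p<n<n+\alpha<q$, Esposito, Leonetti and Mingione \cite{ELM} found densities $|\xi|^p+a(x)|\xi|^q$ with $0\le a\in C^{0,\alpha}$ and a minimizer outside $W^{1,q}_\loc$. With $p=1$, Theorem \ref{T1} covers \eqref{logdp} for $q=1+\alpha/n$. With $\alpha=1-n/r$ and Morrey's embedding, it shows that the Lipschitz continuity proved in \cite{EMMP} in the limit case with $r>n$ holds for systems, and without the logarithm.

Our third result concerns fast growth.

\begin{theorem}\label{T3}
Let $u$ be a local minimizer of \eqref{functional} under \eqref{F0} and \eqref{FG}, with
\begin{equation}\label{sigma}
0<\sigma<\frac\alpha{2(n+\alpha)}.
\end{equation}
Then $u\in W^{1,\infty}_\loc(\Omega;\R^N)$ and, for every $B_R\Subset\Omega$ with $R\le1$,
\[
\|F(\cdot,Du)\|_{L^\infty(B_{R/2})}\le C\Big(1+\frac1{R^n}\int_{B_R}F(x,Du)\,dx\Big)^{\frac\alpha{\alpha-2\sigma(n+\alpha)}},
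\]
where $C=C(n,\alpha,\sigma,\nu,L)$.
\end{theorem}

We do not claim that \eqref{sigma} is optimal, but the standard models satisfy \eqref{FG} for every $\sigma>0$. Let $F(x,\xi)=e_j(x,|\xi|)-e_j(x,0)$, where
\begin{equation}\label{tower}
e_1(x,t)=\exp\big(c_1(x)t^{p(x)}\big),\qquad e_{i+1}(x,t)=\exp\big(c_{i+1}(x)e_i(x,t)\big),
\end{equation}
and $p>1$, $c_i>0$ belong to $C^{0,\alpha}(\overline\Omega)$. For $t\ge1$ we have $tf_t/f\ge p-1$, and the derivatives of $\log f$ with respect to $\log t$ and to the parameters $p,c_i$ are bounded by a constant times a power of $\log(e+f)$. For $t\le1$ the derivatives of $f$ with respect to the parameters are bounded. Hence $(1+f)^{-\sigma}$ is Lipschitz in the parameters, uniformly in $t$, and \eqref{FG} follows.

A freezing argument then completes the Schauder theory.

\begin{corollary}\label{C}
In any of Theorems \ref{T1}, \ref{T2} and \ref{T3}, suppose in addition that $f(x,\cdot)\in C^1(0,\infty)$, and that for each $T\ge1$ there are $C_T\ge1$ and $\kappa\in(0,1]$ such that
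\begin{equation}\label{small}
C_T^{-1}f(x,t)\le tf_t(x,t)\le C_Tf(x,t),\qquad
|f_t(x,s)-f_t(x,t)|\le C_Tf_t(x,t)\Big|\frac{s-t}t\Big|^\kappa
\end{equation}
for $x\in\Omega$ and $s,t\in(0,T]$ with $|s-t|\le t/2$. Then $Du$ is locally H\"older continuous in $\Omega$.
\end{corollary}

Both \eqref{logdp} and \eqref{tower} satisfy \eqref{small}. The proof of the theorems has three stages.
\begin{itemize}
\item In Section \ref{S3} we test the system with $u-v$, where $v$ solves an auxiliary problem that penalizes gradients above a given level. This yields a Caccioppoli type inequality for $(|Du|-k)_+$.
\item In Section \ref{S4} we iterate it on a range of levels near the maximum of $|Du|$ and obtain an a priori estimate.
\item In Section \ref{S5} we transfer the estimate to arbitrary local minimizers.
\end{itemize}

The guiding idea comes from \cite{EMMP}. There the coefficient is split at a height that is chosen anew at each step of the iteration, in terms of the supremum of the gradient, so that the Sobolev inequality absorbs one part with no loss in the exponents. We split a H\"older coefficient at a length scale, again chosen at each step to match the Sobolev inequality. The smooth part calls for the second order computation of \cite[Lemma 3.1]{EMMP}, which goes back to \cite{U77}. As $u$ need not have second derivatives, we carry it out on $v$. The problem defining $v$ does not involve $F$, and the largest eigenvalue of $F_{\xi\xi}$ enters only through the cut-off function.

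Testing with a resolvent is an idea of Brezis and Stampacchia \cite{BrS}. It is related to the flow interchange technique of \cite{MMS}, and $v$ plays a role similar to the Lipschitz truncation of Acerbi and Fusco \cite{AF}. De Giorgi iterations for $|Du|$ under H\"older coefficients were already used in \cite{DM23,DM25}, where they rest on comparison with frozen problems and on fractional estimates.

\section{Preliminary results}

The letters $c,C$ stand for positive constants whose value may change between occurrences. Matrices carry the Euclidean product $\xi:\zeta$ and its norm, and $\mathbf 1_S$ is the indicator function of $S$. We write $\varrho_h$ for a standard mollifier supported in $B_h(0)$.

If $\chi\in W^{1,2}(\R^n)$ has compact support, the embedding of $W^{1,2n/(n+2)}$ into $L^2$ and H\"older's inequality give
\begin{equation}\label{sob}
\int_{\R^n}\chi^2\,dx\le C(n)\,|\{\chi\ne0\}|^{\frac2n}\int_{\R^n}|D\chi|^2\,dx.
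\end{equation}
The next lemma is \cite[Lemma 7.1]{Giusti}.

\begin{lemma}\label{iter}
Let $y_i\ge0$ satisfy $y_{i+1}\le CB^iy_i^{1+\tau}$, with $C,\tau>0$ and $B>1$. If $y_0\le C^{-1/\tau}B^{-1/\tau^2}$, then $y_i\to0$.
\end{lemma}

We also need two elementary facts.

\begin{lemma}\label{mono}
Let $\lambda>0$, $k_0\ge0$, and let $\psi:[0,\infty)\to[0,\infty)$ satisfy $\psi(0)=0$ and $\psi(t)-\psi(s)\ge\lambda(t-s)$ whenever $0\le s\le t$ and $t\ge k_0$. Then $P(\xi)=\psi(|\xi|)\xi/|\xi|$, with $P(0)=0$, satisfies
\[
(P(\xi)-P(\zeta)):(\xi-\zeta)\ge\frac\lambda2|\xi-\zeta|^2\qquad\text{if }\max\{|\xi|,|\zeta|\}\ge k_0.
\]
\end{lemma}

\begin{proof}
Let $t=|\xi|\ge s=|\zeta|$ and $\xi:\zeta=st\cos\vartheta$. The left hand side equals
\begin{equation}\label{polar}
(\psi(t)-\psi(s))(t-s)+(s\psi(t)+t\psi(s))(1-\cos\vartheta).
\end{equation}
Now use $\psi(t)\ge\lambda t$ and $|\xi-\zeta|^2=(t-s)^2+2st(1-\cos\vartheta)$.
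\end{proof}

\begin{lemma}\label{comp}
Assume \eqref{FG} with $\sigma\le1$. If the segment $[x,y]$ lies in $\Omega$ and $|x-y|^\alpha(1+f(x,t))^\sigma\le1/(90L)$, then
\[
|f(y,t)-f(x,t)|\le\tfrac1{10}\big(1+f(x,t)\big).
\]
\end{lemma}

\begin{proof}
If $y'\in[x,y]$ and $1+f(y',t)\le2(1+f(x,t))$, then \eqref{FG} gives
\[
|f(y',t)-f(x,t)|\le9L|x-y|^\alpha(1+f(x,t))^{1+\sigma}\le\tfrac1{10}(1+f(x,t)).
\]
So the continuous function $1+f(\cdot,t)$ never takes the value $2(1+f(x,t))$ on the segment, and the estimate applies at $y'=y$.
\end{proof}

Integrating the first lines of \eqref{PQ} and \eqref{FG}, we find for $t\ge1$
\begin{equation}\label{growth}
\begin{aligned}
&\max\{ct^{p-1},\nu\log t\}\le f(x,t)\le Ct^{q-1}&&\text{under \eqref{PQ}},\\
&f(x,t)\ge\nu t^\nu&&\text{under \eqref{FG}}.
\end{aligned}
\end{equation}
We write $A(x,\xi)=F_\xi(x,\xi)=f(x,|\xi|)\xi/|\xi|$. For $M,T\ge1$ set
\[
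f_M(x,t)=\begin{cases}f(x,t)&\text{if }t\le M,\\ f(x,M)\,t/M&\text{if }t>M,\end{cases}
\qquad f^T(x,t)=f(x,\min\{t,T\}).
\]
Let $F_M$ and $F^T$ be the convex densities obtained from $f_M$ and $f^T$ as in \eqref{F0}, and let $A_M=(F_M)_\xi$. Thus $F_M$ has quadratic growth, $F^T$ has linear growth, and $F^T\le\min\{F,F_M\}$ if $T\le M$.

The following result of Diening, Stroffolini and Verde \cite[Section 2 and Theorem 6.4]{DSV} is used only for Corollary \ref{C}.

\begin{lemma}\label{dsv}
Let $\varphi\in C^1[0,\infty)\cap C^2(0,\infty)$ be an $N$-function such that $\varphi'$ satisfies \eqref{small}, with fixed constants, for all $s,t>0$ with $|s-t|\le t/2$. Put $V(\xi)=(\varphi'(|\xi|)/|\xi|)^{1/2}\xi$ and $P(\xi)=\varphi'(|\xi|)\xi/|\xi|$. Then the quantities
\[
(P(\xi)-P(\zeta)):(\xi-\zeta),\qquad|V(\xi)-V(\zeta)|^2,\qquad\varphi''(|\xi|+|\zeta|)|\xi-\zeta|^2
\]
are comparable. Moreover, every minimizer $v$ of $\int_{B_r}\varphi(|Dv|)\,dx$ with respect to its own boundary values satisfies
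\[
\frac1{\rho^n}\int_{B_\rho}|V(Dv)-(V(Dv))_{B_\rho}|^2\,dx\le C\Big(\frac\rho r\Big)^\tau\frac1{r^n}\int_{B_r}|V(Dv)|^2\,dx
\]
for $0<\rho\le r$, where $(\cdot)_{B_\rho}$ is the mean value. The constants and $\tau>0$ depend only on $n$, $N$ and the constants in \eqref{small}.
\end{lemma}

\section{A Caccioppoli type inequality}\label{S3}

We first construct the test function. In this section, integrals without a domain are taken over $\R^n$.

Let $u\in W^{1,2}(\R^n;\R^N)$, let $\eta\in C^1_0(\R^n)$ with $0\le\eta\le1$, and let $k,h>0$ and $\varepsilon\in(0,1]$. Denote by $v$ the unique minimizer in $W^{1,2}(\R^n;\R^N)$ of
\begin{equation}\label{aux}
\int\Big(|v-u|^2+h^2\eta^2(|Dv|-k)_+^2+\varepsilon|Dv|^2\Big)dx,
\end{equation}
and set
\[
w=u-v,\qquad m=|Dv|,\qquad z=(m-k)_+,\qquad\phi=\eta^2\Big(1-\frac km\Big)_+.
\]
The map $\xi\mapsto(1-k/|\xi|)_+\xi$ is monotone and Lipschitz continuous, and $\varepsilon>0$. The difference quotient method therefore gives $v\in W^{2,2}(\R^n;\R^N)$, and the Euler--Lagrange system reads
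\begin{equation}\label{res}
w=-\dv\big((h^2\phi+\varepsilon)Dv\big)\qquad\text{a.e. in }\R^n.
\end{equation}

\begin{lemma}\label{inter}
Let $0\le\lambda\le\Lambda$. Let $b\in W^{1,2}_\loc(\R^n)$ satisfy $Db=\beta Dm+\gamma$, where $\beta$ is a measurable function and $\gamma\in L^\infty(\R^n;\R^n)$. Suppose that, almost everywhere,
\[
\lambda\le b\le\Lambda,\qquad\lambda\le b+\beta m\le\Lambda,\qquad\beta\ge0\ \text{ on }\{m>2k\}.
\]
Then
\begin{align*}
\int b\,Dv:Dw\,dx\ge{}&h^2\int\Big(\frac\lambda4\eta^2|Dz|^2-4\Lambda z^2|D\eta|^2-|\gamma|m\eta\big(\eta|Dz|+2z|D\eta|\big)\Big)dx\\
&+\varepsilon\int\Big(\lambda|D^2v|^2-|\gamma|m|D^2v|\Big)dx.
\end{align*}
\end{lemma}

\begin{proof}
Put $\psi=h^2\phi+\varepsilon$. We have $D\phi=0$ a.e. on $\{m\le k\}$, while
\begin{equation}\label{dphi}
m\phi=\eta^2z,\qquad mD\phi=\eta^2\frac kmDz+2\eta zD\eta\qquad\text{on }\{m>k\}.
\end{equation}
Since also $|\beta|m\le\Lambda$, both $bDv$ and $\psi Dv$ belong to $W^{1,2}(\R^n)$. By \eqref{res} and integration by parts, justified by density,
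\[
\int b\,Dv:Dw\,dx=\int\dv(bDv)\cdot\dv(\psi Dv)\,dx=\int\sum_{i,s=1}^n(bv_{x_i})_{x_s}\cdot(\psi v_{x_s})_{x_i}\,dx.
\]
As $\sum_sv_{x_s}\cdot v_{x_sx_i}=m\,m_{x_i}$, the last integrand is
\[
b\psi|D^2v|^2+bm\,Dm\cdot D\psi+\psi m\,Db\cdot Dm+(Dv\,Db)\cdot(Dv\,D\psi).
\]
Define
\[
J=b|D^2v|^2+\beta m|Dm|^2,\qquad Q(y,y')=b\,y\cdot y'+\frac\beta m(Dv\,y)\cdot(Dv\,y'),
\]
the latter on $\{m>k\}$ and for $y,y'\in\R^n$. Substituting $Db=\beta Dm+\gamma$, the integrand becomes $\varepsilon I_1+h^2(I_2+I_3)$, where
\[
I_1=J+m\,\gamma\cdot Dm,\qquad I_2=\phi J+Q(Dm,mD\phi),
\]
\[
I_3=\phi m\,\gamma\cdot Dm+(Dv\,\gamma)\cdot(Dv\,D\phi),
\]
and $I_2=I_3=0$ a.e. on $\{m\le k\}$.

From $|Dm|\le|D^2v|$ we obtain
\[
J=b\big(|D^2v|^2-|Dm|^2\big)+(b+\beta m)|Dm|^2\ge\lambda|D^2v|^2,
\]
so that $I_1\ge\lambda|D^2v|^2-|\gamma|m|D^2v|$.

Next, $|Dv\,y|\le m|y|$ shows that $Q(y,y)$ lies between $b|y|^2$ and $(b+\beta m)|y|^2$. Hence $\lambda|y|^2\le Q(y,y)\le\Lambda|y|^2$, and $J\ge Q(Dm,Dm)$ wherever $\beta\ge0$. Considering separately $k<m\le2k$ and $m>2k$, we deduce
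\[
\frac zmJ+\frac kmQ(Dz,Dz)\ge\frac12Q(Dz,Dz).
\]
By \eqref{dphi} and the Cauchy--Schwarz and Young inequalities for $Q$,
\[
I_2\ge\frac12\eta^2Q(Dz,Dz)+2\eta z\,Q(Dz,D\eta)\ge\frac\lambda4\eta^2|Dz|^2-4\Lambda z^2|D\eta|^2.
\]
Finally, again by \eqref{dphi},
\[
|I_3|\le|\gamma|\big(\eta^2z|Dz|+\eta^2k|Dz|+2m\eta z|D\eta|\big)=|\gamma|m\eta\big(\eta|Dz|+2z|D\eta|\big).
\]
Adding the three estimates proves the lemma.
\end{proof}

We now fix a ball $B_r\Subset\Omega$ and levels $1\le k_0<M\le2k_0$. We suppose that there are $0<\lambda\le\Lambda$ and $H>0$ such that
\begin{equation}\label{window}
\begin{cases}
f(x,t)-f(x,s)\ge\lambda(t-s),\\
f_t(x,t)\le\Lambda,\qquad f(x,t)\le\Lambda t,\\
|f(x,t)-f(y,t)|\le H|x-y|^\alpha
\end{cases}
\end{equation}
for all $x,y\in\overline{B_r}$, $t\in[k_0,M]$ and $s\in[0,t]$. We consider weak solutions $u\in W^{1,2}(B_r;\R^N)$ of
\begin{equation}\label{sysM}
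\dv A_M(x,Du)=0,
\end{equation}
and we write
\[
Y(k,\rho)=\int_{B_\rho}(|Du|-k)_+^2\,dx.
\]

\begin{lemma}\label{cacc}
Assume \eqref{window}, and let $u\in W^{1,2}(B_r;\R^N)$ solve \eqref{sysM}. Let $k_0\le k'<k\le M$ and $0<\rho<\rho'\le r$, and put
\begin{equation}\label{scale}
h=\Big(\frac{Y(k',\rho')}{(k-k')^2}\Big)^{\frac1n}.
\end{equation}
Then
\begin{equation}\label{caccineq}
Y(k,\rho)\le C(n)\Big[\frac{H^2h^{2\alpha}}{\lambda^2(k-k')^2}+\frac\Lambda\lambda\,\frac{h^2}{(\rho'-\rho)^2}\Big]Y(k',\rho').
\end{equation}
\end{lemma}

\begin{proof}
Write $Y'=Y(k',\rho')$. Since $Y(k,\rho)\le Y'$ and $\Lambda\ge\lambda$, we may assume $0<h\le(\rho'-\rho)/16$. Extend $u$ to a map in $W^{1,2}(\R^n;\R^N)$. Choose $\eta\in C_0^1(B_{(\rho+\rho')/2})$ with $0\le\eta\le1$, $\eta=1$ on $B_\rho$ and $|D\eta|\le4/(\rho'-\rho)$, so that
\begin{equation}\label{heta}
4h^2|D\eta|^2\le\tfrac14.
\end{equation}
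Let $v_\varepsilon$ minimize \eqref{aux}. We write $w_\varepsilon=u-v_\varepsilon$, we omit the index $\varepsilon$ from $m,z,\phi$, and we set
\[
S_\varepsilon=\{\eta>0\}\cap\{m>k\}.
\]
The symbol $o(1)$ refers to $\varepsilon\to0$ with everything else fixed.

\smallskip
\emph{Step 1. The limit of $w_\varepsilon$.} Lemma \ref{inter} with $b=1$, together with \eqref{heta}, gives
\[
\frac12\int\big(|Du|^2-m^2\big)dx\ge\int Dv_\varepsilon:Dw_\varepsilon\,dx\ge\varepsilon\int|D^2v_\varepsilon|^2dx-\frac14\int m^2dx.
\]
Thus $m$ and $\sqrt\varepsilon\,D^2v_\varepsilon$ are bounded in $L^2$. In particular, for uniformly bounded $\gamma$, the last line of the inequality in Lemma \ref{inter} is at least $-o(1)$.

Comparing $v_\varepsilon$ with $u$ in \eqref{aux} bounds $w_\varepsilon$ in $L^2$. Along a sequence $\varepsilon\to0$, to which we restrict ourselves, we thus have $w_\varepsilon\to w_0$ weakly in $W^{1,2}$ and a.e., and $\varepsilon\Delta v_\varepsilon\to0$ a.e.

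The Sobolev map $\phi Dv_\varepsilon$ vanishes outside $S_\varepsilon$, so its derivatives vanish a.e. there. By \eqref{res}, $w_\varepsilon=-\varepsilon\Delta v_\varepsilon$ a.e. outside $S_\varepsilon$. Setting $W=\{w_0\ne0\}$, we conclude that
\begin{equation}\label{WS}
\mathbf 1_{W\setminus S_\varepsilon}\to0\qquad\text{a.e.}
\end{equation}
In particular $W\subset\{\eta>0\}$ up to a null set, and $w_0\in W_0^{1,2}(B_r;\R^N)$.

\smallskip
\emph{Step 2. The measure of $S_\varepsilon$.} Take $\chi\in C_0^1(B_{\rho'})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{(\rho+\rho')/2}$, and let
\[
X=\int\chi\,(m-k')_+^2\,dx.
\]
Lemma \ref{inter} applies, with $0$ and $1$ in place of $\lambda$ and $\Lambda$, to
\[
b=\chi\Big(1-\frac{k'}m\Big)_+,\qquad\beta=\chi\frac{k'}{m^2}\mathbf 1_{\{m>k'\}},\qquad\gamma=\Big(1-\frac{k'}m\Big)_+D\chi.
\]
Here $\eta\gamma=0$. By the convexity of $\xi\mapsto\frac12(|\xi|-k')_+^2$ and by \eqref{heta},
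\[
\frac12(Y'-X)\ge\int b\,Dv_\varepsilon:Dw_\varepsilon\,dx\ge-\frac14X-o(1).
\]
Hence $X\le3Y'$ for small $\varepsilon$. On $S_\varepsilon$ we have
\[
1\le\frac m{k_0}\le\frac{2m}k\le2\,\frac{m-k'}{k-k'}.
\]
Recalling \eqref{scale}, we obtain
\begin{equation}\label{meas}
|S_\varepsilon|\le\int_{S_\varepsilon}\frac{m^2}{k_0^2}\,dx\le12h^n,\qquad\int z^2|D\eta|^2dx\le\frac{48\,Y'}{(\rho'-\rho)^2}.
\end{equation}

\smallskip
\emph{Step 3. The smooth part of the coefficient.} For $t\in[k_0,M]$ let $a(x,t)=f(x,t)/t$, extended to $x\in\R^n$ by composition with the nearest point projection onto $\overline{B_r}$. Let $a_h(\cdot,t)=a(\cdot,t)*\varrho_h$. Then $a_h\in C^1(\R^n\times[k_0,M])$. By \eqref{window}, both $a_h$ and $a_h+t\,\partial_ta_h$ take values in $[\lambda,\Lambda]$, and
\begin{equation}\label{split}
|a-a_h|\le\frac{Hh^\alpha}{k_0},\qquad h|D_xa_h|\le C(n)\frac{Hh^\alpha}{k_0}.
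\end{equation}
Put $\pi(t)=\min\{\max\{t,k_0\},M\}$ and
\[
\mathcal A(x,\xi)=a_h(x,\pi(|\xi|))\,\xi.
\]
We apply Lemma \ref{inter} to
\[
b=a_h(x,\pi(m)),\qquad\beta=\partial_ta_h(x,\pi(m))\mathbf 1_{\{k_0<m<M\}},\qquad\gamma=D_xa_h(x,\pi(m)).
\]
This is allowed because $M\le2k$, so that $\beta=0$ on $\{m>2k\}$. Young's inequality gives
\[
|\gamma|m\eta\big(\eta|Dz|+2z|D\eta|\big)\le\frac\lambda8\eta^2|Dz|^2+\lambda z^2|D\eta|^2+\frac3\lambda|\gamma|^2m^2\mathbf 1_{S_\varepsilon}.
\]
Using \eqref{meas} and \eqref{split}, we arrive at
\begin{equation}\label{smooth}
\begin{aligned}
\int\mathcal A(x,Dv_\varepsilon):Dw_\varepsilon\,dx\ge{}&\frac{\lambda h^2}8\int\eta^2|Dz|^2dx\\
&-C\frac{\Lambda h^2Y'}{(\rho'-\rho)^2}-C\frac{H^2h^{2\alpha+n}}\lambda-o(1).
\end{aligned}
\end{equation}

\smallskip
\emph{Step 4. The rough part of the coefficient.} Define $Z\in L^2(\R^n;\R^{N\times n})$ by
\[
Z=A_M(x,Du)\ \text{ on }W,\qquad Z=\mathcal A(x,Du)\ \text{ outside }W.
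\]
Since $Dw_0=0$ a.e. outside $W$, testing \eqref{sysM} with $w_0$ yields
\begin{equation}\label{test}
\int Z:Dw_\varepsilon\,dx\to\int Z:Dw_0\,dx=\int_{B_r}A_M(x,Du):Dw_0\,dx=0.
\end{equation}
Lemma \ref{mono} applies to $A_M(x,\cdot)$ with threshold $k_0$, and to $\mathcal A(x,\cdot)$ with threshold $0$. We use the former on $W\cap S_\varepsilon$, where $m>k_0$ and $A_M(x,Dv_\varepsilon)=a(x,\pi(m))Dv_\varepsilon$. We use the latter elsewhere. With \eqref{split}, this gives almost everywhere
\[
\big(Z-\mathcal A(x,Dv_\varepsilon)\big):Dw_\varepsilon\ge\frac\lambda2|Dw_\varepsilon|^2-R_\varepsilon|Dw_\varepsilon|\ge\frac\lambda4|Dw_\varepsilon|^2-\frac{R_\varepsilon^2}\lambda,
\]
where
\[
R_\varepsilon=Hh^\alpha\frac m{k_0}\mathbf 1_{W\cap S_\varepsilon}+|Z-\mathcal A(x,Du)|\,\mathbf 1_{W\setminus S_\varepsilon}.
\]
By \eqref{meas}, \eqref{WS} and dominated convergence, $\int R_\varepsilon^2\,dx\le12H^2h^{2\alpha+n}+o(1)$. We integrate the pointwise inequality, add \eqref{smooth}, and use \eqref{test} and the second estimate in \eqref{meas}. The result is
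\begin{equation}\label{almost}
\int|Dw_\varepsilon|^2dx+h^2\int|D(\eta z)|^2dx\le C\frac{H^2h^{2\alpha+n}}{\lambda^2}+C\frac\Lambda\lambda\,\frac{h^2Y'}{(\rho'-\rho)^2}+o(1).
\end{equation}

\smallskip
\emph{Step 5. Conclusion.} Since $|S_\varepsilon|\le12h^n$, inequality \eqref{sob} gives
\[
\int(\eta z)^2dx\le Ch^2\int|D(\eta z)|^2dx.
\]
On $B_\rho$ we have $(|Du|-k)_+\le|Dw_\varepsilon|+\eta z$. Hence $Y(k,\rho)$ is at most $C(n)$ times the left hand side of \eqref{almost}. Letting $\varepsilon\to0$ and recalling that $h^n=Y'/(k-k')^2$, we get \eqref{caccineq}.
\end{proof}

\section{The a priori estimate}\label{S4}

We first iterate Lemma \ref{cacc}, keeping track of $\lambda$, $\Lambda$ and $H$.

\begin{lemma}\label{degiorgi}
There is $\varepsilon_*=\varepsilon_*(n,\alpha)>0$ with the following property. Assume \eqref{window}, let $u\in W^{1,2}(B_r;\R^N)$ solve \eqref{sysM}, and let $0<\delta\le M-k_0$. If
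\begin{equation}\label{smallness}
\int_{B_r}F_M(x,Du)\,dx\le\varepsilon_*\lambda\delta^2\ell^n,\qquad\text{where}\quad\ell=\min\Big\{\Big(\frac{\lambda\delta}H\Big)^{\frac1\alpha},\ r\Big(\frac\lambda\Lambda\Big)^{\frac12}\Big\},
\end{equation}
then $|Du|\le k_0+\delta$ a.e. in $B_{r/2}$.
\end{lemma}

\begin{proof}
Set
\[
k_i=k_0+\delta(1-2^{-i}),\qquad\rho_i=\frac r2(1+2^{-i}),\qquad y_i=\frac{Y(k_i,\rho_i)}{\delta^2\ell^n}.
\]
By \eqref{window}, $F_M(x,\xi)\ge\frac\lambda2(|\xi|-k_0)_+^2$. Thus $y_i\le y_0\le2\varepsilon_*$, and we may assume $2\varepsilon_*\le1$. At the $i$-th step the scale \eqref{scale} equals $\ell(4^{i+1}y_i)^{1/n}$. By \eqref{caccineq} and the definition of $\ell$,
\[
y_{i+1}\le C4^i\Big[(4^{i+1}y_i)^{\frac{2\alpha}n}+(4^{i+1}y_i)^{\frac2n}\Big]y_i\le C(n)\,16^i\,y_i^{1+\frac{2\alpha}n}.
\]
If $\varepsilon_*$ is small, Lemma \ref{iter} gives $y_i\to0$, and so $Y(k_0+\delta,r/2)=0$.
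\end{proof}

From now on we refer to the assumptions of Theorems \ref{T1}, \ref{T2} and \ref{T3} as cases i), ii) and iii), respectively. In this section, constants depend only on the parameters listed in the corresponding theorem. We define
\[
\begin{aligned}
&g(x,t)=t,&&\theta=p-\frac n2(q-p)&&\text{in cases i) and ii)},\\
&g(x,t)=tf(x,t),&&\theta=1-2\sigma\,\frac{n+\alpha}\alpha&&\text{in case iii)}.
\end{aligned}
\]
In all cases $\theta>0$, and $g(x,\cdot)$ is continuous, unbounded, and strictly increasing where it is positive. The number
\[
\omega=p-\frac n\alpha(q-p)
\]
vanishes in case i) and is positive in case ii). For $E>0$ we put $\Gamma(E)=1+E^{1/\omega}$ in case ii), and $\Gamma(E)=1$ in the other two cases.

\begin{lemma}\label{reduce}
There is $C_0\ge1$ with the following property. Let $B_\rho(x_0)\Subset\Omega$ with $\rho\le1$. Let $E>0$, with $E\le1/C_0$ in case i), and let $M$ satisfy
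\begin{equation}\label{large}
g(x_0,M)\ge C_0\Gamma(E),\qquad\rho^ng(x_0,M)^\theta\ge C_0E.
\end{equation}
Then $M>1$ and there is $r\in(0,\rho]$ such that:
\begin{itemize}
\item[(a)] $g(x,M)\ge\frac45g(x_0,M)$ for $x\in B_r(x_0)$;
\item[(b)] every solution $u\in W^{1,2}(B_r(x_0);\R^N)$ of \eqref{sysM} with $\int_{B_r(x_0)}F_M(x,Du)\,dx\le E$ satisfies
\[
g(x_0,|Du|)\le\tfrac34g(x_0,M)\qquad\text{a.e. in }B_{r/2}(x_0).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Define $k_0$ and $\delta$ by
\[
g(x_0,k_0)=\tfrac12g(x_0,M),\qquad g(x_0,k_0+\delta)=\tfrac34g(x_0,M).
\]
Statement (b) follows from Lemma \ref{degiorgi} once we check that $1\le k_0<M\le2k_0$, that \eqref{window} holds, and that $E\le\varepsilon_*\lambda\delta^2\ell^n$.

\smallskip
\emph{Cases i) and ii).} Take $r=\rho$ and $C_0\ge4$. Then $M\ge4$, $k_0=M/2$, $\delta=M/4$, and (a) is trivial. We have $f_t\ge cM^{p-2}$ on $[M/4,M]$, and this interval contains at least half of $[s,t]$ whenever $t\in[M/2,M]$ and $0\le s\le t$. By \eqref{PQ} and \eqref{growth}, conditions \eqref{window} therefore hold with
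\[
\lambda=cM^{p-2},\qquad\Lambda=CM^{q-2},\qquad H=CM^{q-1}.
\]
Consequently
\[
\varepsilon_*\lambda\delta^2\ell^n\ge c\min\{M^\omega,\rho^nM^\theta\}.
\]
For $C_0$ large the right hand side is at least $E$. This follows from \eqref{large} and, in case i), from $E\le1/C_0$.

\smallskip
\emph{Case iii).} Write $\ff=f(x_0,M)$. If $C_0>2L$, then $k_0>1$ because $g(x_0,1)\le L$. By \eqref{growth}, $C_0\le M\ff\le\ff\,(\ff/\nu)^{1/\nu}$, so $\ff\ge5L$ for $C_0$ large. The identity $k_0f(x_0,k_0)=M\ff/2$ and the monotonicity of $f$ give
\[
k_0\ge M/2,\qquad f(x_0,k_0)\ge\ff/2.
\]
On $[k_0,M]$ we have $g_t(x_0,t)\le2L\ff^{1+\sigma}$, whence $\delta\ge M\ff^{-\sigma}/(8L)$.

Choose $r=\min\{\rho,(180L\ff^\sigma)^{-1/\alpha}\}$. Lemma \ref{comp} gives
\[
|f(x,t)-f(x_0,t)|\le\tfrac15f(x_0,t)\qquad\text{on }\overline{B_r(x_0)}\times[k_0,M].
\]
This proves (a), and shows that $\frac25\ff\le f\le\frac65\ff$ on this set. Let $(x,t)$ belong to it. For $1\le s\le t$, the first inequality in \eqref{FG} implies
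\[
f(x,t)-f(x,s)\ge f(x,t)\Big(1-\Big(\frac st\Big)^\nu\Big)\ge\nu\,\frac{f(x,t)}t\,(t-s).
\]
For $s<1$ we have $f(x,s)\le L\le f(x,t)/2$. Hence \eqref{window} holds with
\[
\lambda=\frac{\nu\ff}{5M},\qquad\Lambda=\frac{3L\ff^{1+\sigma}}M,\qquad H=9L\ff^{1+\sigma}.
\]
It follows that $\lambda\delta/H\ge c\,\ff^{-2\sigma}$ and $r(\lambda/\Lambda)^{1/2}\ge c\rho\,\ff^{-\sigma/\alpha-\sigma/2}$. Thus $\ell\ge c\rho\,\ff^{-2\sigma/\alpha}$, and
\[
\varepsilon_*\lambda\delta^2\ell^n\ge c\rho^nM\,\ff^{1-2\sigma-\frac{2n\sigma}\alpha}=c\rho^nM\ff^\theta\ge c\rho^ng(x_0,M)^\theta.
\]
By \eqref{large}, this is at least $E$ if $C_0$ is large.
\end{proof}

\begin{theorem}\label{apriori}
In any of the cases i), ii), iii), let $B_R\Subset\Omega$ with $R\le1$. Let $u\in W^{1,\infty}(B_R;\R^N)$ be a weak solution of $\dv A(x,Du)=0$ with $\int_{B_R}F(x,Du)\,dx\le E$, where $E>0$, and $E\le1/C_0$ in case i). Then
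\begin{equation}\label{apest}
g(x,|Du|)\le C\,\Gamma(E)+C\Big(\frac E{R^n}\Big)^{\frac1\theta}
\end{equation}
for a.e. $x\in B_{2R/3}$.
\end{theorem}

\begin{proof}
For $x\in B_R$ set $d(x)=\operatorname{dist}(x,\partial B_R)$ and
\[
m^*(x)=\lim_{s\to0}\|Du\|_{L^\infty(B_s(x))},\qquad G(x)=g(x,m^*(x)).
\]
Then $|Du|\le m^*$ a.e., and $G$ is bounded and upper semicontinuous. We may assume $G\not\equiv0$, so that $d^{n/\theta}G$ attains a positive maximum at some $x_0\in B_R$.

Let $c_1\in(0,1)$ be defined by $(1-c_1)^{-n/\theta}=26/25$, and let $\rho=c_1d(x_0)$. By maximality, $G\le\frac{26}{25}G(x_0)$ on $B_\rho(x_0)$. Define $M$ by
\[
g(x_0,M)=\tfrac{13}{10}G(x_0).
\]
Suppose that both inequalities in \eqref{large} hold. By Lemma \ref{reduce}(a), for $x\in B_r(x_0)$,
\[
g(x,m^*(x))\le\tfrac{26}{25}G(x_0)=\tfrac45g(x_0,M)\le g(x,M).
\]
So $|Du|\le M$ a.e. in $B_r(x_0)$. On this ball $u$ therefore solves \eqref{sysM}, and $F_M(x,Du)=F(x,Du)$. Lemma \ref{reduce}(b) now gives
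\[
G(x_0)\le\tfrac34g(x_0,M)=\tfrac{39}{40}G(x_0),
\]
which is impossible.

Hence one of the inequalities in \eqref{large} fails. That is, either $G(x_0)\le C_0\Gamma(E)$ or $d(x_0)^nG(x_0)^\theta\le CE$. In both cases
\[
\max_{B_R}\,d^{n/\theta}G\le CR^{n/\theta}\Gamma(E)+CE^{1/\theta}.
\]
Since $d\ge R/3$ on $B_{2R/3}$, estimate \eqref{apest} follows.
\end{proof}

\section{The approximation}\label{S5}

We begin by checking that mollification approximates the energy.

\begin{lemma}\label{lav}
In any of the cases i), ii), iii), let $u\in W^{1,1}_\loc(\Omega;\R^N)$ satisfy $F(x,Du)\in L^1_\loc(\Omega)$, and let $u_\varepsilon=u*\varrho_\varepsilon$. Then, for every $B_R\Subset\Omega$,
\[
\lim_{\varepsilon\to0}\int_{B_R}F(x,Du_\varepsilon)\,dx=\int_{B_R}F(x,Du)\,dx.
\]
\end{lemma}

\begin{proof}
Here constants may depend on $u$ and $B_R$, but not on $x$ or $\varepsilon$. Put $U=1+F(\cdot,Du)$. It suffices to show that, for small $\varepsilon$,
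\begin{equation}\label{dom}
F(x,Du_\varepsilon(x))\le C\,(U*\varrho_\varepsilon)(x)\qquad\text{for }x\in B_R.
\end{equation}
Indeed, the left hand side converges a.e. and the right hand side converges in $L^1(B_R)$, so Vitali's theorem applies.

Fix $x\in B_R$. We shall find $T\ge1$ such that
\begin{equation}\label{FT}
F^T(x,\xi)\le C\big(1+F(y,\xi)\big)\qquad\text{for all }\xi\text{ and all }|y-x|\le\varepsilon.
\end{equation}
Jensen's inequality then gives
\begin{equation}\label{jensen}
F^T(x,Du_\varepsilon(x))\le C\,(U*\varrho_\varepsilon)(x)\le C\varepsilon^{-n},
\end{equation}
and \eqref{dom} follows provided that $|Du_\varepsilon(x)|\le T$.

In cases i) and ii) we have $|\xi|^p\le C(1+F(y,\xi))$ by \eqref{growth}. Hence $|Du_\varepsilon(x)|\le T:=C\varepsilon^{-n/p}$. By \eqref{PQ},
\begin{align*}
F^T(x,\xi)&\le F^T(y,\xi)+L\varepsilon^\alpha\big(1+\min\{|\xi|,T\}\big)^{q-1}|\xi|\\
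&\le F(y,\xi)+L\varepsilon^\alpha(1+T)^{q-p}(1+|\xi|)^p.
\end{align*}
Since $n(q-p)/p\le\alpha$, the factor $\varepsilon^\alpha(1+T)^{q-p}$ is bounded, and \eqref{FT} holds.

In case iii), for small $\varepsilon$, define $T>1$ by $1+f(x,T)=(90L\varepsilon^\alpha)^{-1/\sigma}$. By Lemma \ref{comp}, $f(x,t)\le2(1+f(y,t))$ for all $t\le T$. Thus $F^T(x,\xi)\le2(|\xi|+F(y,\xi))$, which implies \eqref{FT}. If $|\xi|\ge T$, then by \eqref{FG}
\[
F^T(x,\xi)\ge\int_1^Tf(x,t)\,dt\ge\frac1L\int_1^Tf(x,t)^{-\sigma}f_t(x,t)\,dt\ge c\,\varepsilon^{-\frac{\alpha(1-\sigma)}\sigma}-C.
\]
By \eqref{sigma}, $\alpha(1-\sigma)/\sigma>n$. So \eqref{jensen} forces $|Du_\varepsilon(x)|<T$ for all small $\varepsilon$, uniformly in $x$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}]
Set $\varepsilon_0=1/(2C_0)$. Let $B_R$ be as in the relevant statement, and fix $E>\int_{B_R}F(x,Du)\,dx$, with $E\le1/C_0$ in case i). For large $j$ put $u_j=u*\varrho_{1/j}$ and $M_j=j+\|Du_j\|_{L^\infty(B_R)}$. Let $v_j$ minimize
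\[
\int_{B_R}F_{M_j}(x,Dv)\,dx\qquad\text{in }u_j+W_0^{1,2}(B_R;\R^N).
\]
The density is convex and $C^1$ in $\xi$, with quadratic growth from above and below. So $v_j$ exists and solves \eqref{sysM} with $M=M_j$. By minimality and Lemma \ref{lav},
\begin{equation}\label{energy}
\limsup_{j\to\infty}\int_{B_R}F_{M_j}(x,Dv_j)\,dx\le\int_{B_R}F(x,Du)\,dx<E.
\end{equation}

We have $g(x_0,M_j)\ge\nu M_j$. Hence, for large $j$, conditions \eqref{large} hold with $M=M_j$ and $\rho=R/4$ at every $x_0\in B_{3R/4}$. By Lemma \ref{reduce}(b), $|Dv_j|\le M_j$ a.e. in $B_{3R/4}$. On this ball $v_j$ is therefore a Lipschitz solution of $\dv A(x,Dv_j)=0$ with energy at most $E$. By Theorem \ref{apriori}, $v_j$ satisfies \eqref{apest} a.e. in $B_{R/2}$, with $C$ independent of $j$.

For fixed $T\ge1$ and large $j$,
\[
F_{M_j}(x,\xi)\ge F^T(x,\xi)\ge(|\xi|-T)_+\inf_\Omega f(\cdot,T),
\]
and the infimum tends to infinity with $T$ by \eqref{growth}. In view of \eqref{energy}, the sequence $(Dv_j)$ is equi-integrable. A subsequence of $(v_j)$ thus converges weakly in $W^{1,1}$ to some $v\in u+W_0^{1,1}(B_R;\R^N)$. Using lower semicontinuity for $F^T$ and then letting $T\to\infty$, we find
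\[
\int_{B_R}F(x,Dv)\,dx\le\int_{B_R}F(x,Du)\,dx.
\]
For each $x$, inequality \eqref{apest} confines the gradient to a closed ball. Such a constraint is preserved under weak limits, so $v$ satisfies \eqref{apest} a.e. in $B_{R/2}$.

Finally, we compare $u$ with $(u+v)/2$. By minimality and convexity, $F(x,\cdot)$ is affine on the segment $[Du(x),Dv(x)]$ for a.e. $x\in B_R$. Hence
\[
\big(A(x,Du)-A(x,Dv)\big):(Du-Dv)=0\qquad\text{a.e. in }B_R.
\]
Since $f(x,\cdot)$ is positive and strictly increasing on $[1,\infty)$, formula \eqref{polar} shows that $Du=Dv$ a.e. on $\{|Du|>1\}$. Elsewhere $g(x,|Du|)\le L$. Thus $u$ satisfies \eqref{apest} a.e. in $B_{R/2}$.

Letting $E$ decrease to $\int_{B_R}F(x,Du)\,dx$ gives the three estimates. In case i) we use $\theta=p(2-\alpha)/2$, and in case iii) we use $F(x,\xi)\le g(x,|\xi|)$. Every point of $\Omega$ is the centre of an admissible ball, so $u$ is locally Lipschitz continuous.
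\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Fix an open set $\Omega'\Subset\Omega$ and $T\ge1$ such that $|Du|\le T$ a.e. in $\Omega'$. Then $\dv A(x,Du)=0$ weakly in $\Omega'$. By \eqref{PQ} or \eqref{FG},
\[
|A(x,\xi)-A(y,\xi)|\le C|x-y|^\alpha\qquad\text{for }x,y\in\Omega',\ |\xi|\le T.
\]
Let $B_r=B_r(x_0)\subset\Omega'$ with $r\le1$. The constants below do not depend on $x_0$ or $r$.

Define $\varphi$ by $\varphi(0)=\varphi'(0)=0$ and $\varphi''(t)=f_t(x_0,\min\{t,T\})$. By \eqref{small}, $\varphi$ satisfies the assumptions of Lemma \ref{dsv} with the constants $C_T$ and $\kappa$. Moreover, $P(\xi)=A(x_0,\xi)$ for $|\xi|\le T$. Let $v$ minimize $\int_{B_r}\varphi(|Dv|)\,dx$ with the boundary values of $u$. Comparison with $u$ gives $\int_{B_r}(|Dv|+|V(Dv)|^2)\,dx\le Cr^n$. Testing both systems with $u-v$, we obtain
\[
\int_{B_r}|V(Du)-V(Dv)|^2dx\le C\int_{B_r}\big(A(x_0,Du)-A(x,Du)\big):(Du-Dv)\,dx\le Cr^{n+\alpha}.
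\]
By \eqref{F0} and \eqref{small}, $\varphi''(t)\ge c\,t^{C_T-1}$ for $0<t\le2T$. Therefore $|\xi-\zeta|^{1+C_T}\le C|V(\xi)-V(\zeta)|^2$ for $|\xi|,|\zeta|\le T$. Together with the decay estimate in Lemma \ref{dsv}, this yields, for $\rho\le r$,
\[
\frac1{\rho^{2n}}\int_{B_\rho}\int_{B_\rho}|Du(x)-Du(y)|^{1+C_T}\,dx\,dy\le C\Big(\frac r\rho\Big)^nr^\alpha+C\Big(\frac\rho r\Big)^\tau.
\]
For $\rho=r^{1+\alpha/(2n)}$, the right hand side is at most a constant times a positive power of $\rho$. Campanato's characterization of H\"older continuity \cite[Theorem 2.9]{Giusti} concludes the proof.
\end{proof}

\end{document}
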